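\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{sub}{}[section]
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ka}{{\mathcal A}}\newcommand{\kc}{{\mathcal C}}
\newcommand{\kd}{{\mathcal D}}\newcommand{\ke}{{\mathcal E}}
\newcommand{\kg}{{\mathcal G}}\newcommand{\kh}{{\mathcal H}}
\newcommand{\ki}{{\mathcal I}}\newcommand{\kk}{{\mathcal K}}
\newcommand{\kl}{{\mathcal L}}\newcommand{\ko}{{\mathcal O}}
\newcommand{\kr}{{\mathcal R}}\newcommand{\kt}{{\mathcal T}}
\newcommand{\kv}{{\mathcal V}}\newcommand{\m}{{\mathfrak m}}
\newcommand{\bn}{{\mathbf n}}\newcommand{\bh}{{\mathbf h}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\sm}{{\mathsf m}}\newcommand{\sD}{{\mathsf D}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\eps}{\varepsilon}\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\mix}{mix}
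\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Murphy's law for instantons]{Murphy's law up to nilpotents for the
moduli spaces of mathematical instantons over $\P_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced singularity of finite type over $\mathbb Z$ occurs
in characteristic zero, up to a smooth factor, on the reduction of a moduli
space of rank 2 instanton bundles over $\P_3$. The components on which it
occurs are generically non--reduced.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An $n$--instanton is a rank 2 vector bundle $\ke$ on $\P_3$ with $c_1=0$,
$c_2=n$ and $H^0\ke=H^1\ke(-2)=0$. Let $MI(n)$ be the moduli scheme of these
bundles over an algebraically closed field $\Bbbk$ of characteristic $0$.
Coand\u a, Tikhomirov and Trautmann proved in \cite{CTT} that $MI(5)$ is smooth
and irreducible. The same has long been conjectured for all $n$, and proofs
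have been published, see \ref{conj}.

The main result of this paper is that the conjecture is false, and that there
is no restriction at all on the singularities of the underlying varieties.

\medskip\noindent{\bf Theorem:} {\em Let $X$ be a scheme of finite type over
$\mathbb Z$ and $x$ a closed point of $X_\Bbbk$. There is an integer $e$ with
the following property. For all large $N$ and $n=N(N-2)-2e$ there is an
$n$--instanton $\ke$ such that $(MI(n)_{\rm red},[\ke])$ is smoothly
equivalent to $((X_\Bbbk)_{\rm red},x)$, and every irreducible component of
$MI(n)$ through $[\ke]$ is generically non--reduced.}\medskip

In particular, arbitrarily many components can meet in one point, and a
component with its reduced structure need not be normal or Cohen--Macaulay.

We obtain the bundles by modifying $\ko^2$ along $N$ planes, see Section
\ref{s2}. The modification depends on an almost arbitrary form $F$ of degree
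$N-2$ and on $N$ lines in $\P_5$. Each incidence imposed on two of the lines
lowers $c_2$ by $2$. The tangent space of $MI(n)$ is larger than that of the
family, but the additional directions have to satisfy about $N^3/6$ quadratic
equations, see Section \ref{s3}. For a suitable degeneration of $F$ these
equations localize at the triple points of the planes, and they are solved in
Sections \ref{s4}--\ref{s6}. It follows in Section \ref{s7} that the family
fills an open set of $MI(n)_{\rm red}$. Mn\"ev's theorem is applied in Section
\ref{s8}.

We do not determine the nilpotent structure. So Murphy's law for the schemes
$MI(n)$ themselves is not proved here. Nor do we treat all large $n$, or find
the first $n$ for which the conjecture fails.

\section*{Notations}
\begin{itemize}
\item $\P=\P_3$ and $\ko=\ko_\P$. We extend $\Bbbk$ freely. {\em General}
parameters are algebraically independent over the field of the data chosen
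before them.
\item Smooth equivalence of pointed schemes is the equivalence relation
generated by smooth morphisms.
\item $N$ is a large integer. {\em Bounded} means bounded independently of $N$.
The letter $r$ stands for a bounded integer which may increase in the course
of an argument.
\item If $Z$ is finite, a class in $H^1(X\ssm Z,\mathcal F)$ has a {\em local
part} in $H^2_x(\mathcal F)$ at each $x\in Z$. If $X$ is a surface in $\P$ and
$\mathcal F=\omega_X$, the residues of the local parts add up to zero. On a
plane, $H^1(\P_2\ssm Z,\ko(d))$ is the space of all families of local parts
which annihilate the forms of degree $-3-d$. We call them {\em relations} for
that degree.
\item A dot denotes a first order variation.
\end{itemize}

\section{Instanton bundles}\label{s1}

\begin{sub}
An $n$--instanton $\ke$ is stable. The completion of $MI(n)$ at $[\ke]$ is its
deformation space, with tangent space $H^1\End\ke$, and
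\begin{equation}\label{rr}
h^1\End\ke=8n-3+h^1\End\ke(-4)
\end{equation}
by Riemann--Roch and Serre duality.
\end{sub}

\begin{sub}\label{conj}{\bf The conjecture} states that $MI(n)$ is smooth and
irreducible of dimension $8n-3$. For $n\le4$ this is due to Barth, Hartshorne,
Ellingsrud--Str\o mme and Le Potier, see the references in \cite{CTT}. For
$n=5$ see \cite{KO} and \cite{CTT}. For arbitrary $n$, irreducibility and the
dimension $8n-3$ are asserted by Tikhomirov in \cite{T1}, \cite{T2}, and
smoothness and the dimension $8n-3$ by Jardim and Verbitsky in \cite{JV}.

Our results contradict these assertions for large $n$. The contradiction
follows already from the construction and a parameter count, see \ref{excess}.
We have not tried to locate the faulty steps in those papers, and we use none
of their results.
\end{sub}

\begin{sub}{\bf Related results:}
(1) Murphy's law was formulated by Vakil \cite{V}, who deduced it from
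Mn\"ev's theorem for many moduli spaces, including those of stable sheaves. We
follow him in using incidence schemes as the source of singularities.

(2) Generically non--reduced components of moduli of rank 2 sheaves on $\P_3$
were found by Kleppe \cite{K} and Lavrov \cite{L}, starting from non--reduced
components of Hilbert schemes of curves, such as Mumford's.

(3) Our construction is a composition of two elementary transformations in the
sense of Maruyama. It was suggested by the instanton sheaves attached to curves
with a theta characteristic, see \cite{JMT}. The sheaf $\kh$ below is a
degenerate analogue of the sheaf of an even set of nodes, see \cite{Cat}.
\end{sub}

\section{Instantons and arrangements of planes}\label{s2}

\begin{sub}\label{adm}{\bf Definition:} Let $\Gamma$ be a graph with $e$ edges
on a finite set $J$. A pair $ij$ is called {\em loose} if it is an edge and
{\em glued} otherwise. For linear forms $g_i,a_i$ on $\P$ we put
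$a_{ij}=a_i-a_j$, $S_i=\{g_i=0\}$ and $\ell_{ij}=S_i\cap S_j$. Let $Y_\Gamma$
be the scheme of all $(g_i,a_i)_{i\in J}$ with distinct $g_i$ and
\[
a_{ij}\wedge(g_i-g_j)=0\qquad\text{for all loose } ij .
\]
A point of $Y_\Gamma$ is {\em admissible} if the following holds.
\begin{enumerate}
\item[(i)] Any three $g_i$ are independent, and $a_{ij}|\ell_{ij}\ne0$ for
glued $ij$.
\item[(ii)] For each $x\in\P$, either the planes through $x$ split into groups
of at most three, two planes being glued if and only if they are in the same
group; or $x$ is a {\em fork}. This means that exactly three planes
$S_i,S_j,S_l$ pass through $x$, that $ij$ is the only loose pair among them,
and that $a_{il}(x)\neq0$.
\end{enumerate}
\end{sub}

\begin{sub}{\bf The arrangement:} Fix an admissible point. We add general pairs
$(g_k,a_k)$, $k\in K$, glued to all others, so that $|J|+|K|=N$. Conditions (i)
and (ii) remain true. Let $G=\prod g_i$, $G_i=G/g_i$, $G_{ij}=G/g_ig_j$ and so
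on, and let $S=\{G=0\}$. Each glued line $\ell_{ij}$ has one {\em base point}
$z_{ij}$, the zero of $a_{ij}$. Let $Z$ consist of the base points and of the
points on three or more planes. Let $U$ be the complement of $Z$ and of the
loose lines.

The points of $Z$ on the planes $S_k$, $k\in K$, are base points, forks, and
intersections of three mutually glued planes. The set of the last ones is
$\Pi=\Pi_0\cup\Pi_1\cup\Pi_2$, where the subscript is the number of planes
from $J$. The points of $Z$ on no $S_k$ form a set $Z_J$ which does not depend
on $N$.

Let $G^{(3)}=\sum_{i<j<l}G_{ijl}$. For a form $F$ of degree $N-2$ consider the
rational function
\begin{equation}\label{phi}
\varphi_i=\sum_{j\ne i}\frac{a_{ij}}{g_j-g_i}
+g_i\,\frac{F+2a_iG^{(3)}}{G_i}\pmod{g_i^2}
\end{equation}
on the double plane $2S_i$. On $S_i$ it equals $s_1/s_2$, where
$s_1|S_i=\sum_ja_{ij}G_{ij}$ and $s_2|S_i=G_i$.

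Let $Y^+$ be the scheme of all $(g,a,F)$ over $Y_\Gamma$ with
\begin{equation}\label{Fcond}
F+2a_iG^{(3)}=0\quad\text{on every loose line }\ell_{ij}.
\end{equation}
A solution is $F=\sum l_{ijl}G_{ijl}$, where the linear form $l_{ijl}$ equals
$-2a_i$ on $\ell_{ij}$ if $ij$ is loose, and likewise for the other two pairs.
We may add to $F$ multiples of $G_{ij}$ for glued pairs and of $G_{ijl}$ for
mutually glued triples. In particular the values of a general solution $F$ at
the points of $\Pi$ are algebraically independent.
\end{sub}

\begin{sub}\label{lines}{\bf The lines:} Put $x=g_i$, $y=g_j$. If $ij$ is
glued, then near $\ell_{ij}\ssm Z$
\[
\frac1{\varphi_i}\equiv\frac{y-x}{a_{ij}}-\frac{xy}{a_{ij}^2}
\Bigl(\frac F{G_{ij}}+2\sum_{l\ne i,j}\frac{a_l}{g_l}\Bigr)\pmod{x^2,y^2}.
\]
This is symmetric in $i,j$. Hence the $\varphi_i$ define a morphism
$\varphi:2S\cap U\to\P_1$, with value $\infty$ on the glued lines.

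If $ij$ is loose, then $\varphi_i,\varphi_j$ are regular near $\ell_{ij}\ssm Z$
and agree on the line. So locally
\[
\varphi_i=\varphi_0+x\psi_i,\qquad\varphi_j=\varphi_0+y\psi_j ,
\]
and $\psi_i,\psi_j$ are well defined on $\ell_{ij}$. At the fork
$\ell_{ij}\cap S_k$, $k\in K$, both have a double pole with leading term
$a_{ik}/g_k^2$. Adding $fG_{ik}$ to $F$ adds $f/g_k$ to $\psi_i$ and does not
change $\psi_j$. Therefore, for general $F$, the functions $\psi_i,\psi_j$ have
no common zero and no zero in $Z$, and the residues of $\psi_i-\psi_j$ at these
forks are algebraically independent.
\end{sub}

\begin{sub}\label{constr}{\bf Proposition:} {\em For general $F$ the sheaf
\[
\ke=\{(p_1,p_2)/G\in\ko(S)^2\ |\ p_1\equiv\varphi_ip_2\bmod g_i^2
\text{ for all }i\}
\]
is an $n$--instanton with $n=N(N-2)-2e$. These bundles form a flat family over
a neighbourhood of the given point in $Y^+$.}

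\begin{proof}
The sheaf $\ke$ is reflexive. Define $\kh$ by
\[
0\to\k h\to\bigoplus\ko_{S_i}\xrightarrow{\ u_i+u_j\ }
\bigoplus_{ij\text{ glued}}\ko_{\ell_{ij}}\to0 .
\]
The second map is surjective by (ii). Let
$\kl\subset\bigoplus\ko_{S_i}(N-1)$ be generated by the sections $G_i|S_i$ and,
for glued $ij$, by $e_{ij}=(G_{ij}|S_i,-G_{ij}|S_j)$. Then
\[
0\to\bigoplus\ko_{S_i}\to\kl\to
\bigoplus_{ij\text{ glued}}\ko_{\ell_{ij}}(1)\to0 .
\]
Thus $\kh(-1)$ and $\kl(-2)$ have no cohomology.

The sheaf $\kh$ has depth 2. Away from the forks, $\kh$ and $\kl$ split
according to the groups in (ii), and multiplication by $G_i$, $G_{ij}$ or
$G_{ijl}$ identifies corresponding summands. At a fork, $\kl$ is the kernel of
a surjection from the sheaf $\kh$ of three glued planes onto
$\ko_{\ell_{ij}}$. So $\kl$ has depth 2 as well. Note that $s_1,s_2\in H^0\kl$.

For a local section $u$ of $\kh(1)$ the products $us_1,us_2$ are sections of
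$\ko_S(N)$. The vectors with polar part $u(s_1,s_2)/G$ form a sheaf
$\kg\subset\ko(S)^2$, with
\[
0\to\ko^2\to\kg\xrightarrow{\sigma}\kh(1)\to0 .
\]
Put $\pi(p)=\bigl(G_i(p_1-\varphi_ip_2)|S_i\bigr)_i$ for $p\in\kg$. By
\ref{lines} this lies in $\kl$ at the generic points of all lines, hence
everywhere. The kernel of $\pi:\kg\to\kl$ is $\ke$. Indeed this can be checked
in codimension 2, and at the generic point of a loose line $\ke(-S)$ is
generated by the columns of
\begin{equation}\label{M}
\begin{pmatrix}xy&0\\ w&xy\end{pmatrix},\qquad w=y/\psi_i+x/\psi_j .
\end{equation}

We show that $\pi$ is surjective. The sheaf $\kt=\kl/(s_1,s_2)$ is supported on
$\P\ssm U$. Replacing $F$ by $F+F'$ replaces $\pi$ by $\pi-F'\sigma$. At a
point of $Z$ which is not a fork, a suitable $F'$ is an isomorphism
$\kh(1)\to\kl$. At a fork, $\kl$ is generated by $e_{il}$ and $e_{jl}$, we have
$s_1\equiv a_{il}(e_{il}+e_{jl})$ modulo $\m\kl$, and $F'=G_{il}$ maps $\kh(1)$
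onto $\kt$. On the rest of a loose line we use that $\psi_i,\psi_j$ have no
common zero.

It follows that $\ke(-2)$ has no cohomology. Since $c_1(\ke)=0$, we get
$c_3(\ke)=2\chi\ke(-2)=0$, and $\ke$ is locally free by \cite[Prop.~2.6]{H}.
Moreover $H^0\kh(1)=0$ and $s_1,s_2$ are independent, so $H^0\ke=0$. Finally
$c_2=\chi\kl(-1)-\chi\kh=2\binom N2-2e-N$. The sheaves $\kh,\kl,\kg$ and the
map $\pi$ are defined in the same way over $Y^+$, and the sheaves are flat.
\end{proof}
\end{sub}

Let $\kr=\ke\cap\ko^2$ be the kernel of $\ko^2\to\kl$. It does not depend on
$F$. Let $\mathfrak a\subset\ko$ be the ideal generated by the
$(a_{ij}G_{ij})^r$ for glued $ij$.

\begin{sub}\label{kill}{\bf Lemma:} {\em (a) $\mathfrak a$ annihilates
$\kt\cong\kh(1)/\sigma(\ke)$.

(b) $\kr$ is locally free outside $Z$ and at the forks. At every point $x$,
$\m_x^r$ annihilates $H^2_x(\kr)$.}

\begin{proof}
(a) $G_{ij}\kl$ is supported on $S_i\cup S_j$. There the ideal $(s_1,s_2)$
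contains $(a_{ij}G_{ij})^3$.

(b) At a fork $\kt$ is generated by $e_{il}$. The relation
$g_ie_{il}=g_je_{jl}$ and the section $s_2$ give two elements of its
annihilator with linear parts $g_i+g_j$ and $g_i$. Hence
$\kt\cong\ko_{\ell_{ij}}$ there, as on the rest of the loose line outside $Z$.
So $\kr$ is free at these points.

Let $\kr_{ij}\supset\kr\supset G_{ij}\kr_{ij}$ be the sheaf defined by the
conditions on $S_i\cup S_j$ alone. It is the module of syzygies of three
functions whose ideal contains a bounded power of $a_{ij}G_{ij}$ if $ij$ is
glued, and of $G_{ij}$ otherwise. This ideal annihilates $H^2_x(\kr_{ij})$.
Near $x$ these forms have no other common zero, and up to units they are
products of a bounded number of linear forms.
\end{proof}
\end{sub}

\section{The Method}\label{s3}

We are going to show that every formal arc in $MI(n)$ through $[\ke]$ lifts to
$Y^+$. The obstruction is compared with a deformation of $\kr$, and is measured
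by its local parts at $\Pi$.

\begin{sub}\label{frames}{\bf Local parts:} Let $q_0,q_1,q_2$ be forms which
restrict to $s_1^2,s_1s_2,s_2^2$ on $S$. Choose local lifts $\varphi$ and
$\chi$ of $\varphi$ and $1/\varphi$ on the charts $s_2\ne0$ and $s_1\neq0$, and
write $\varphi\chi=1+G^2\tau$. Then $\ke$ has the frames
\[
e_1=(\varphi,1)/G,\quad e_2=(-G,0)\qquad\text{and}\qquad
e_1'=(1,\chi)/G,\quad e_2'=(0,G),
\]
\begin{equation}\label{trans}
e_1=\varphi e_1'-\tau e_2',\qquad e_2=-G^2e_1'+\chi e_2' .
\end{equation}
Here $\kr=\langle Ge_1,e_2\rangle$, and $e_2$ spans the kernel $\ka$ of
$\sigma$ on $S\cap U$.

We identify traceless endomorphisms with $S^2\ke$. The sheaf
\[
\ki=\End_0\ke\cap\End_0\kr=\langle Ge_1^2,e_1e_2,e_2^2\rangle
\]
governs the deformations of the pair $(\ke,\ka)$ on $U$. The quotient
$\End_0\ke/\ki$ is $\ko_S(2)$, with generator $q_2e_1^2$.

The restriction of $\End_0\kr$ to $S\cap U$ has the global frame
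$q_2Ge_1^2$, $e_1e_2$, $e_2^2/Gq_2$. We denote this frame for $F=0$ by
$T^2,T,1$. For arbitrary $F$ it is then $(T-F)^2,T-F,1$. Thus the traceless
part of a class $v\in H^1(U,\End\kr)$ restricts to a polynomial
\[
P(T)=\nu T^2+\dots,\qquad\nu\in H^1(S\cap U,\ko_S(2-N)),
\]
and the map $v\mapsto P$ does not depend on $F$.

Let $p$ be a point of $\Pi$ or a base point outside $Z_J$. Let $\kappa(F)$ be
the class of $-q_1\tau$ in $H^2_p(\ko_S)$. It is the extension class of
$\ka\subset\ke|S$. Adding $F'$ to $F$ adds $F'G/q_2$ to $\varphi$ and
$-F'G/q_0$ to $\chi$. Hence $\kappa$ is a polynomial with coefficients
independent of $F$:
\[
\kappa(T)=\kappa_0+2\kappa_1T+\kappa_2T^2,\qquad\kappa_2=[1/q_1],\qquad
\kappa'(F)=[(q_2\varphi^2-q_0)/Gq_0].
\]
We write $\kappa(T,F)=\kappa_0+\kappa_1(T+F)+\kappa_2TF$. The following three
formulas for the local part $P_p$ are obtained by inserting \eqref{trans}.

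(a) A local section $W$ of $\ko_S(2)$ has a coboundary $\partial W$ with values
in $\ki$, represented by $W(q_2e_1^2-q_0e_1'^2)$. For this class
\begin{equation}\label{PW}
P_p=2W\,(T-F)\,\kappa(T,F).
\end{equation}

(b) On $U$ there is an exact sequence
\begin{equation}\label{quot}
0\to\End\kr\to\Hom(\kr,\ko^2)\to\ko_S(2N-2)\oplus\ko_S(N)\to0 .
\end{equation}
A section $(\Phi,\dot G)$ of the last sheaf varies $G$ by $\dot G$ and varies
the function $\varphi$ for $F=0$ by $\Phi/q_2$. Its coboundary has
\begin{equation}\label{PPhi}
P_p=\dot G(\kappa_0-\kappa_2T^2)-\Phi\kappa'(T).
\end{equation}

(c) A variation $(\dot G,\dot\varphi)$ of the data defining $\ke$ gives the
coboundary of the cochain $2(\dot G/G)e_1e_2+(\dot\varphi/G^2)e_2^2$. This has
values in $\ki$, and
$P_p=-2(T-F)\kappa_2\bigl(\dot G(T-F)+q_2\dot\varphi\bigr)$. The induced
deformation of $\kr$ is given by $(q_2\dot\varphi-2F\dot G,\,2\dot G)$.
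If the variation comes from a variation of $(g,a,F)$, then varying the identity
for $\kappa'(F)$ gives $2q_2\dot\varphi\,\kappa_2=\dot G\kappa'(F)$. So in that
case
\begin{equation}\label{PG}
P_p=-\dot G\,(T-F)\,\kappa'(T).
\end{equation}

At a base point $\varphi$ is, for one regular function $F_0$ in place of $F$,
the quotient of two lifts of $s_1,s_2$. So there $\kappa(T)=(T-F_0)^2\kappa_2$
is annihilated by $s_1$ and $s_2$. At $p\in\Pi$ we compute $\kappa$ in
\ref{model}. For the moment we only need that $\kappa_2$ and, for general $F$,
$\kappa'(F)$ have poles of order exactly 3, and that $\dot G\kappa_2=0$ with
$\dot G=\sum\dot g_iG_i$ implies $\dot g_i(p)=0$ for the three planes through
$p$.
\end{sub}

The maps sending $(g,a,F)$ to
\[
(cg,ca,c^{N-2}F),\quad(g,a+l,F-2lG^{(3)}),\quad(g,ca,cF),\quad(g,a+cg,F),
\]
for scalars $c$ and linear forms $l$, generate a group $\mathbf G$ of dimension
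7. It acts on $Y^+$ with finite stabilizer at our point. The first two maps fix
$\varphi$, and the last two compose it with affine maps. So $\mathbf G$
preserves $[\ke]$.

\begin{sub}\label{imm}{\bf Lemma:} {\em The kernel of the Kodaira--Spencer map
$TY^+\to H^1\End\ke$ is the tangent space of the $\mathbf G$--orbit.}

\begin{proof}
For a vector in the kernel, the cochain in (c) differs by a regular cochain
from a global map $\Xi:\ke(-S)\to\ko^2$. The coefficient of $q_2e_1^2$ in $\Xi$
is a section $W$ of $\ko_S(2)$ with bounded poles along the loose lines, and
\eqref{PW} equals \eqref{PG} up to sign. The poles of order 3 show that $W$
vanishes on $\Pi$. So $W=0$, and then $\dot G|S=0$.

Now the coefficient of $q_2Ge_1^2$ is a section of $\ko_S(2-N)$ with bounded
poles, hence zero. So $\Xi$ is a constant matrix. It fixes the value $\infty$
of $\varphi$ on the glued lines. Thus modulo $\mathbf G$ we may assume
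$\dot\varphi=0$.

We have $\dot g_i=\gamma_ig_i$. The poles of \eqref{phi} along the glued lines
show that all $\gamma_i$ are equal, say zero, and that the $\dot a_i$ agree on
the glued lines. So $\dot a_i=l+\lambda_ig_i$. Finally $\dot\varphi=0$ gives
$\lambda_i=0$ and $\dot F=-2lG^{(3)}$.
\end{proof}
\end{sub}

\begin{sub}\label{excess}{\bf Remark:} For $J=\emptyset$ the family therefore
has dimension $\binom{N+1}3+8N-7$ in $MI(N^2-2N)$. This exceeds $8n-3$ for
large $N$.
\end{sub}

\begin{sub}\label{defV}{\bf Definition:} Let $\kv\subset H^1(U,\End\kr)$ be the
space of classes $v$ such that
\begin{enumerate}
\item[(V1)] $P_p$ has a pole of order $\le3$ at each $p\in\Pi$;
\item[(V2)] $s_1$ and $s_2$ annihilate the local parts of $\nu$ at the base
points outside $Z_J$;
\item[(V3)] at the generic point of each loose line
$v=\partial(\Phi,\dot G)$, where $\Phi$ and $\dot G$ have poles of order
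$\le r$ on both planes.
\end{enumerate}
A {\em test form} is a form of degree $N-6$ which lies in $\mathfrak a$ at all
points outside $\Pi$. Neither $\kv$ nor the test forms depend on $F$.
\end{sub}

Let $\ke_t$ be a deformation of $\ke$ over $\Bbbk[[t]]$ which is induced modulo
$t^\mu$ by a point of $Y^+$. Lift this point to arbitrary parameters
$\tilde y=(\tilde g,\tilde a,\tilde F)$ over $\Bbbk[[t]]$, ignoring the
equations of $Y^+$. These still define a surface $S_t$ and a pair
$(\ke(\tilde y),\ka(\tilde y))$ on $U$.

\begin{sub}\label{step}{\bf Proposition:} {\em The subbundle $\ka$ given modulo
$t^\mu$ lifts to $\ka_t\subset\ke_t|S_t$ modulo $t^{\mu+1}$ on $U$ with the
following properties. Let $v\in H^1(U,\ki)$ be the difference of
$(\ke_t,\ka_t)$ and $(\ke(\tilde y),\ka(\tilde y))$.

(a) Near each $p\in\Pi$ we have $v=\partial W_p$ with $W_p$ regular, and the
image of $v$ in $H^1(U,\End\kr)$ lies in $\kv$.

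(b) For each quadric $\rho$ there is another such lift, with the functions
$W_p+\rho$.

(c) For every test form $h$,}
\begin{equation}\label{quad}
\sum_{p\in\Pi}\Res_p\bigl(h\,W_p^2\,\kappa(F)\bigr)=0 .
\end{equation}

\begin{proof}
Let $S'$ be the union of the planes joined along the glued lines only. Then
$H^1\ko_{S'}(2)=0$. To see this, represent a class by quadrics on the glued
lines which satisfy the cocycle condition at the mutually glued triples. On the
surface $\bigcup_{k\in K}S_k$ they form a coboundary. After subtracting it, the
quadrics on the lines $\ell_{ik}$ come from a conic on $S_i$, for each
$i\in J$. After subtracting these, the remaining quadrics vanish at $|K|$
points each.

Consider $\sigma$ modulo $t^\mu$ as a section of $\ke_t\otimes\kh(1)$ on
$S'_t$, and choose local lifts $\sigma_\alpha$ to all orders. The products
$\sigma_\alpha\wedge\sigma_\beta$ are divisible by $t^\mu$ and form a cocycle
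modulo $t^{2\mu}$. So they equal $t^\mu(W_\beta-W_\alpha)$ modulo $t^{2\mu}$,
with sections $W_\alpha$ of $\ko_{S'_t}(2)$. Outside the finitely many zeros of
$\sigma$ we move the line spanned by $\sigma_\alpha$ by
$t^\mu W_\alpha\in\Hom(\ka,\ke|S/\ka)$. The resulting subbundles glue to
$\ka_t$ modulo $t^{2\mu}$. We may add $\rho$ to all $W_\alpha$, which gives
(b). Near $\Pi$ and the base points outside $Z_J$ the family $\ke(\tilde y)$ is
a bundle with a section $\sigma$. Hence $v=\partial W_p$ there, and (V1), (V2)
follow from \eqref{PW}.

The obstruction to lifting $\ka_t$ modulo $t^{2\mu+1}$ is a class in
$H^1(\ko(2))$ on the complement of a finite set in $S'$. We compute its local
parts. By \eqref{trans}, the line spanned by $e_2+uWq_2e_1$ on $S$ is also
spanned by
\[
e_2'+\bigl(uW+u^2W^2q_1\tau+\cdots\bigr)q_0e_1' .
\]
Taking $u=t^\mu$, we see that the local part is $W^2$ times the extension class
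of $\ka\subset\ke|S$, up to sign. By \ref{kill}(a) it is annihilated by
$\mathfrak a$, for $r$ large enough. A test form $h$ vanishes on the loose
lines, so it multiplies $\ko_{S'}(2)$ into $\omega_S=\ko_S(N-4)$. The residue
theorem gives (c).

It remains to check (V3) for a loose line $\ell_{ij}$. By changing $\tilde a_i$
and $\tilde F$ in order $\ge\mu$ we can satisfy the equations of $Y^+$ which
belong to this one line. We call the result a {\em local lift}. This changes
$v$ by a class $\partial(\Phi,0)$ with bounded poles. Afterwards
$v=\partial W$ at the generic point of the line, where $W$ is regular on each
plane. We may assume $W|S_j=0$. Choose a local section $e_0$ of $\ke$ with
$\sigma(e_0)|S_i=1$. Then $\partial W$ comes from the endomorphism
$We_0\otimes(e_0\wedge\cdot)$ along $S_i$ and from $0$ along $S_j$. Subtracting
$Wg_i^{-1}(\varphi_i,1)\otimes(e_0\wedge\cdot)$ turns both into sections of
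$\Hom(\kr,\ko^2)$, with bounded poles along the line. Their images in
\eqref{quot} give the required $(\Phi,\dot G)$.
\end{proof}
\end{sub}

\section{The triple points}\label{s4}

\begin{sub}\label{model}{\bf The leading term of $\kappa$:} Let
$p=S_1\cap S_2\cap S_3\in\Pi$. We use the coordinates $x_i=g_i$, with
$G_{123}(p)=1$. The module $H^2_p(\ko_S)$ has as a basis the monomials in the
$x_i^{-1}$ which involve at most two variables. In products, monomials with a
positive exponent are dropped. The {\em order} is the degree in the $x_i^{-1}$,
and the residue is the constant term. A cocycle with expansions $c_{ij}$ along
the three lines $\ell_{ij}$ represents the cyclic sum of $(c_{12}-c_{13})|S_1$.

Let $\alpha_1=a_{23}(p)$ and cyclically, and let
$\beta_i=2a_i(p)-\frac23\sum_ja_j(p)$. We translate $T$ by a constant and put
$a=a_{12}(p)$, $u=a_{13}(p)$, $v=a_{23}(p)$, $z=T+\beta_3$. For $F=T$ and
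$x_3=1$ the leading homogeneous parts of \eqref{phi} are
\begin{align*}
\varphi_1&=\phantom{-}a/x_2+u+x_1\bigl(a/x_2^2+(2u+z)/x_2+u\bigr),\\
\varphi_2&=-a/x_1+v+x_2\bigl(-a/x_1^2+(2v+z)/x_1+v\bigr).
\end{align*}
By the second line we can take $-v/a^2-v(u+2z)x_2/a^3$ as the coefficient of
$x_1^2$ in $\chi$. On $S_1$ the function $-q_1\tau$ is the coefficient of
$x_1^2$ in $1/\chi$, which is
\[
\frac a{x_2^3}+\frac{3u+v+2z}{x_2^2}+\frac{3u^2+uv+2z(u+v)+z^2}{a\,x_2}
+\frac{u(u^2+uv+2zv-z^2)}{a^2}+\cdots .
\]
Now choose $c_i$ with $c_i^2=\alpha_i$ and put $X_i=c_ix_i$. Adding the six
expansions, we find that $\kappa$ has order 3, with leading part
\begin{equation}\label{kappa}
\kappa^0(T)=\sum_jc_j\,(T^2+2\beta_jT-\beta_j^2-\beta_i\beta_l)\,\theta_j,
\qquad\theta_j=X_j^{-1}(X_i^{-2}+X_l^{-2}-X_j^{-2}),
\end{equation}
where $\{i,j,l\}=\{1,2,3\}$.

For a vector $\mathbf v\in\Bbbk^3$ put $\theta_{\mathbf v}=\sum v_j\theta_j$.
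We write $\kappa^0(T)=\theta_{\bn(T)}$, with
\[
\bn(T)=\bn_0+2T\bh_0+T^2\bc,\qquad\bh(T)=\bh_0+T\bc .
\]
The vector $\bn(T)$ is isotropic for the standard scalar product. We identify
vectors with linear forms in the $X_i$, and also with linear forms in the
$X_i^{-1}$. For a quadratic form $q=\sum_{i\le j}q_{ij}X_iX_j$ we have
$q\theta_{\mathbf v}=[q]\mathbf v$, where $[q]$ is the symmetric matrix with
entries $q_{ij}$ off the diagonal and $q_{11}+q_{22}+q_{33}-2q_{ii}$ on it. Let
$\mix q=(q_{23},q_{13},q_{12})$. We call a symmetric matrix {\em mixed} if its
diagonal is zero. If no coordinate of $\mathbf v$ vanishes, then the maps
$\mathbf w\mapsto\mix(\mathbf{wv})$ and $O\mapsto O\mathbf v$, for $O$ mixed,
are bijective. From $\sum\beta_i=0$ one gets
\begin{equation}\label{trace}
O(\bh,\bh)=O(\bn,\bc)\ \text{ for $O$ mixed},\qquad
[f^2](\bh,\bh)-[f^2](\bn,\bc)=-4\alpha_1\alpha_2\alpha_3\,f\cdot f
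\end{equation}
for every linear form $f$.
\end{sub}

\begin{sub}\label{data}{\bf Definition:} The {\em data} of a polynomial $P(T)$
of degree $\le2$ with coefficients in $H^2_p(\ko_S)$ are the triple
$(\sm,\sD,\sd)$, where
\begin{itemize}
\item $\sm\in\Bbbk^3$ consists of the coefficients of the monomials
$T^2X_i^{-1}X_j^{-1}$, $i\ne j$;
\item $\sD(T)$ is the part of order 1, modulo the polynomials $O\bh(T)$ with
$O$ mixed;
\item $\sd(T)$ is the part of order 0.
\end{itemize}
Given a linear form $f$, the data are {\em trivial} if they are the data of
\[
\rho\,(T-f)\kappa^0(T,f)+
(\delta_1x_2x_3+\delta_2x_1x_3+\delta_3x_1x_2)(T-f)\,\partial_T\kappa^0(T)
\]
for some scalars $\rho,\delta_1,\delta_2,\delta_3$. Then $\sm=\rho\mix(f\bc)$.
\end{sub}

\begin{sub}\label{local}{\bf Proposition:} {\em Let
$(\alpha_1:\alpha_2:\alpha_3)$ with sum zero and $f$ be general, and let
$\lambda$ be transcendental over the field of $\alpha$ and $f$. For a
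polynomial $W$ let $\mathsf z$ be the data of
\[
P=W\,(T-\lambda-f)\,\kappa^0(T,\lambda+f),\qquad\text{and let }\
Q=\Res\bigl(W^2\kappa^0(\lambda+f)\bigr).
\]
(a) If $\mathsf z=0$, then $P=0$.

(b) $Q$ is the value at $\lambda$ of a rational function whose coefficients are
algebraic over the field of $\alpha,f,\mathsf z$. If this function is constant,
then $\mathsf z$ is trivial.}

\begin{proof}
1) Let $W_j$ be the homogeneous parts of $W$. Fix a representative $\sD$. Then
the part of order 1 of $P$ is $\sD(T)+O\bh(T)$ with $O$ mixed. In this step
$\bn,\bh,\sD,\sd$ and their derivatives are evaluated at $\lambda$. With
$\vartheta=T-\lambda$ we have
\[
P=W\bigl(\vartheta^2(\theta_\bh+f\theta_\bc)
+\vartheta(\theta_\bn-f^2\theta_\bc)-f(\theta_\bn+f\theta_\bh)\bigr).
\]
Put $O'=O+W_0[f^2]$. Comparing coefficients gives
\begin{equation}\label{sys}
\begin{gathered}
\mix(W_1\bh+W_0f\bc)=\sm,\qquad\sD+[W_1f]\bn+O'\bh=0,\\
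\sd+\sD'\cdot f+O'(\bc,f)+[W_1f](\bh,f)=0,
\end{gathered}
\end{equation}
\begin{equation}\label{sys2}
[W_2]\bn=\sD'+O'\bc,\quad\tfrac12\sD''=[W_2]\bh+[W_1f]\bc,\quad
\sd'=W_3\theta_\bn-W_1f^2\theta_\bc .
\end{equation}
These equations imply that
\[
\tr\sD:=\bh\cdot\sD'-\tfrac12\bn\cdot\sD''-\bc\cdot\sD
\]
vanishes. This number depends neither on $\lambda$ nor on the representative.

The equations \eqref{sys} say that $(W_0,W_1,O)$ is a critical point of
\begin{multline*}
\Lambda=2W_0(\sd+\sD'\cdot f)+2\sD\cdot W_1
+W_1^2f\theta_\bn+2W_0W_1f^2\theta_\bh+W_0^2f^3\theta_\bc\\
+2O\cdot\bigl(\mix(W_1\bh+W_0f\bc)-\sm\bigr).
\end{multline*}
Inserting \eqref{sys2} into $\partial\Lambda/\partial\lambda$ gives
\[
2(W_0W_3+W_1W_2)\theta_\bn+2f(2W_0W_2+W_1^2)\theta_\bh
+2f^2W_0W_1\theta_\bc=Q .
\]
So, if the Hessian of $\Lambda$ is invertible and $\Psi(\lambda)$ is the
critical value, then $Q=\Psi'(\lambda)$.

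2) We claim that the determinant of the Hessian is a polynomial of degree 4 in
$\lambda$ with simple roots. Let $(W_0,V)$ be the solution of
$\mix(V\bh+W_0f\bc)=0$ with $W_0=\prod(\lambda+\beta_i)$, and put
$V'=\lambda V+W_0f$. Up to a constant the determinant is
\[
f\,(V^2\theta_{\bn_0}+2VV'\theta_{\bh_0}+V'^2\theta_\bc).
\]
Here $V$ has degree $\le2$ in $\lambda$. So has $V'$, because
$\mix(V\bh_0+V'\bc)=0$. Hence the degree is $\le4$, and one example suffices.
Take $\beta=(1,-1,0)$, $y_i=c_iX_i$ and $f=y_1+y_2+2y_3$. Then
\begin{align*}
V&=(3+2\lambda-\lambda^2)y_1+(3-2\lambda-\lambda^2)y_2-2\lambda^2y_3,\\
V'&=2\lambda\bigl((1+\lambda)y_1+(1-\lambda)y_2-y_3\bigr),
\end{align*}
and the determinant is a non--zero multiple of $(5\lambda^2-9)(\lambda^2+3)$.

If $\mathsf z=0$, it follows that $W_0,W_1,O$ vanish. This proves (a).

3) Now regard $\lambda$ as a variable and suppose that $\Psi'$ is constant. At
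a simple root of the determinant, the inverse of the Hessian has a simple pole
whose residue is symmetric of rank 1. As $\Psi$ has no pole, the critical point
has no pole either. So $W_0,W_1,O$ are polynomials in $\lambda$.

Use the first equation of \eqref{sys} to eliminate $W_1$. Then $\Lambda$
becomes a quadratic polynomial in $W_0$. Its constant term has degree $\le1$ in
$\lambda$, and its leading coefficient has degree $4-6=-2$. Since
$\deg\Psi\le1$, we obtain $W_0=\rho+\rho'\lambda$. The first equation now gives
$W_1=-\rho'f$, and the second gives $O=O_0+\lambda O_1$ and
\[
\sD=\rho'[f^2](\bn_0+\lambda\bh_0)-(\rho[f^2]+O_0+\lambda O_1)\bh .
\]
By \eqref{trace}, $\tr\sD$ is a non--zero multiple of $\rho'$. So $\rho'=0$.
The third equation gives $\sd=O_1(\bh,f)$. These are trivial data.
\end{proof}
\end{sub}

\begin{sub}\label{rank}{\bf Lemma:} {\em For general $F(p)$ the map
$W\mapsto P_p$ in \eqref{PW} has rank $11$. Its image contains \eqref{PG} for
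all $\dot G=\sum\delta_iG_i$ with $\delta_i$ regular at $p$.}

\begin{proof}
The map factors through $\ko_S/\m_p^4$, whose graded pieces have dimensions
$1,3,6,9$. On them it induces $W_j\mapsto(W_j\theta_\bn,W_j\theta_\bh)$, of
ranks $1,3,5,2$. It remains to find an element of the kernel which vanishes to
order exactly 2. Since $s_1\notin\m\kl$, the module $\kt_p$ has fewer
generators than $\kh_p$. So some $e_0\in\ke_p$ has $\sigma(e_0)\notin\m\kh$.
Then $W=\sigma(e_0)^2$ vanishes to order exactly 2 and lifts to
$e_0^2\in\End_0\ke$.

For the second assertion we solve $2W\kappa(T,F)=\dot G\kappa'(T)$. In order 1
we need a symmetric matrix with $[W_2]\bn=O\bh$ and $[W_2]\bh=O\bc$, for a
given mixed $O$. It exists by \eqref{trace}. The part of order 0 is then
adjusted by $W_3$.
\end{proof}
\end{sub}

\section{Linear algebra on general planes}\label{s5}

In this section we consider only the planes indexed by $K$. We choose general
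scalars $f_{ij}=f_{ji}$ and put $\varpi_{ij}=f_{ij}/a_{ij}$. A {\em cocycle} is
a skew family of rational sections $u_{ij}$ of $\ko_{\ell_{ij}}(d)$ with
$u_{ij}+u_{jl}+u_{li}=0$ at every triple point $p_{ijl}$.

\begin{sub}\label{L1}{\bf Lemma:} {\em On $s\ge6$ general lines of a plane let
$Q_j$ be rational sections of $\ko(1)$, each with at most a simple pole at one
given general point. If they agree at the crossings, they are the restrictions
of a linear form.}

\begin{proof}
Divide $Q_j$ by the equations of the other lines and take the coboundary in
$H^1(\ko(1-s))$ of the punctured plane. In the sum over $j$ the local parts at
the crossings cancel. What remains is a relation among $s$ general points for
the degree $s-4$, hence zero. So the $Q_j$ have no poles.
\end{proof}
\end{sub}

\begin{sub}\label{coc}{\bf Lemma:} {\em A cocycle without poles has the form
$u_i-u_j$ with forms $u_i$ on $S_i$. For $d\le1$ and large $|K|$, a cocycle
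with at most simple poles at the base points has no poles.}

\begin{proof}
The first assertion is the vanishing of $H^1\ko(d)$ on a surface in $\P$. In
the second, the residue theorem turns the poles into a linear relation among
the base points for the degree $|K|-4-d$. So it suffices to show that the base
points of $s\gg0$ planes are independent for the degree $s-5$.

Let $s\ge7$ and add a plane $\{g=0\}$. Multiplication by $g$ maps the relations
for $s+1$ planes to those for $s$ planes. It is injective, because up to $s+1$
general points of a plane are independent for the degree $s-4$. This remains
true if the new plane passes through one old base point. If that point occurs
in a relation, the map is then not surjective. By semicontinuity the number of
relations decreases strictly with $s$ until it is zero.
\end{proof}
\end{sub}

\begin{sub}\label{LM}{\bf Lemma:} {\em Let $|K|$ be large. For ordered pairs
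let $Q_{ij}$ be a section of $\ko_{\ell_{ij}}(1)$ with at most a simple pole at
$z_{ij}$, and let $\rho$ be a section of $\ko(2)$ on the set of triple points.
If always
\begin{equation}\label{eqM}
Q_{ij}-Q_{il}=\rho\,(\varpi_{ij}-\varpi_{il})\quad\text{at }p_{ijl},
\end{equation}
then $\rho$ is the restriction of a quadric.}

\begin{proof}
For $I\subset K$ let $M(I)$ be the space of all $\rho$ which occur for the
planes in $I$. We claim that $M(I\cup l)\to M(I)$ is injective for $|I|\ge7$.
If $\rho=0$ on $I$, then by \ref{L1} we may assume $Q_{ij}=0$ for $i,j\in I$.
Then
\begin{equation}\label{tour}
Q_{il}\,(\varpi_{jl}+\varpi_{ij})=Q_{jl}\,(\varpi_{il}-\varpi_{ij})
\quad\text{at }p_{ijl}.
\end{equation}
By specializing $f_{ij}$ this becomes $Q_{il}(p_{ijl})=0$ or
$Q_{jl}(p_{ijl})=0$, as we wish. We can arrange that each $Q_{il}$ gets
$\lfloor(|I|-1)/2\rfloor$ zeros. So for general $f$ all $Q_{il}$ vanish, and so
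does $\rho$.

Thus the dimension of $M(I)$ becomes constant, and we can choose $I$ such that
$M(I\cup j\cup l)\cong M(I)$. Take $\rho\in M(I)$. Its extensions to $I\cup j$
and $I\cup l$ do not depend on $f_{jl}$. With the normalization of \ref{L1},
neither do $Q_{ij},Q_{il},Q_{ji}$ for $i\in I$, nor, by \eqref{eqM},
$\rho(p_{ijl})$. Now subtract the equations
$Q_{jl}=Q_{ji}+\rho(\varpi_{jl}-\varpi_{ji})$ for two general values of
$f_{jl}$. We find that $\rho$ is a quadric on $\ell_{jl}$. By symmetry this
holds on all lines, so $\rho$ is a quadric. By injectivity the same holds
for $K$.
\end{proof}
\end{sub}

\begin{sub}\label{LE}{\bf Lemma:} {\em Let $|K|$ be large. Let $b_{ij}$ be
linear and $w_{ij}$ quadratic forms on the lines $\ell_{ij}$. Suppose that at
each triple point there are scalars $\delta_i,\delta_j,\delta_l,\omega$ such
that, for its three lines,
\begin{equation}\label{eqE}
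b_{ij}=\delta_i+\delta_j,\qquad
w_{ij}=a_{ij}(\delta_i-\delta_j)+\omega a_{ij}^2 .
\end{equation}
Then \eqref{eqE} holds with linear forms $\delta_i$ on $S_i$ and a constant
$\omega$.}

\begin{proof}
The $w_{ij}/a_{ij}$ form a cocycle. By \ref{coc} we may assume $w=0$. Then the
$a_{ij}b_{ij}$ form a cocycle, so $a_{ij}b_{ij}=\rho_i-\rho_j$ with conics
$\rho_i$. Consider $\rho_i$ on the graph $\Lambda_i\subset\P_4$ of $a_i|S_i$.
These graphs are general planes. They meet in the points over the $z_{ij}$, and
there the $\rho_i$ agree. It suffices to show that they come from a quadric of
$\P_4$. For then $\rho_i=\rho+la_i+ca_i^2$ and $b_{ij}=l+c(a_i+a_j)$, which is
\eqref{eqE} with $\delta_i=l/2+ca_i$ and $\omega=-c$.

For $s\ge7$ planes, a compatible family of conics has at most one extension to
a further general plane. Suppose that some family does not come from a quadric.
No quadric contains three general planes, so we may assume
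$\rho_1=\rho_2=\rho_3=0\ne\rho_4$. Through a general point of $\Lambda_4$ there
is a line meeting $\Lambda_1,\Lambda_2,\Lambda_3$. Add a general plane through
this line. Extensions to it are still unique, but our family has none. By
semicontinuity the dimension decreases strictly with $s$ until only the
quadrics remain.
\end{proof}
\end{sub}

\section{A rigidity result}\label{s6}

We return to all $N$ planes, with general scalars $f_{ij}$ for the glued pairs.
At $p\in\Pi$ let $f$ be the linear part of $F^1=\sum f_{ij}G_{ij}$. Proposition
\ref{local} applies at $p$, because one of the three planes belongs to $K$. Let
$\kv_d\subset\kv$ consist of the classes whose $P_p$ have order $\le d$ at all
$p\in\Pi$.

\begin{sub}\label{linedata}{\bf Description of $\kv$ by data on lines:}
Let $\xi_1,\xi_2\in H^1(U,\kr^*)$ be the images of $v\in\kv$ under
\eqref{quot}. On $U$ we have $\kr^*=\kg$, and $\xi_1,\xi_2$ map to
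$s_1\nu,s_2\nu$ in $H^1(\kh(1))$, up to sign. A hat on a sheaf on $S\ssm Z$
will mean that bounded poles along the loose lines are allowed on each plane.

By (V3), $v$ is given on a cover of $\P\ssm Z$ by a cocycle $(\xi_1,\xi_2)$ and
a cochain $(\Phi,\dot G)$ with bounded poles, whose coboundary is the image of
the cocycle. Writing locally $\dot G=s_2u_1-s_1u_2$ with
$u_1,u_2\in\hat\kh(1)$, we extend $\nu$ to a class in
$H^1(S\ssm Z,\hat\ko_S(2-N))$ such that $s_1\nu,s_2\nu$ are the images of
$\xi_1,\xi_2$ in $H^1(\hat\kh(1))$.

At a point where $\xi_1,\xi_2$ have no local part, the local part of
$\nu_i=\nu|S_i$ is that of $\dot G/s_1s_2$. Hence \ref{kill}(b) gives the
following. At a fork $p_{ijk}$, $k\in K$, the local parts of $\nu_i,\nu_j$
vanish and that of $\nu_k$ has order $\le3$. At the points of $Z_J$ the local
parts of $\xi_1,\xi_2$ and of all $\nu_i$ are annihilated by $\m^r$.

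\smallskip
(a) {\em If $s_1\nu=0$ in $H^1(\hat\kh(1))$, then $\xi_1=0$. Likewise for
$\xi_2$.}

Let $\kk=\kr^*/\ko^2\subset\hat\kh(1)$. Along a loose line, $\kk$ consists of
the pairs with simple poles and equal residues. The group
$H^1(\P\ssm Z,\kr^*)$ embeds in $H^1(\kk)$, so $\xi_1$ is the coboundary of a
section $u$ of $\hat\kh(1)/\kk$. Multiply $u$ by a form of bounded degree which
lies in $\m^r$ at $Z_J$ and vanishes on no loose line. Then $u$ is induced near
every point of $Z$ by a section of $\hat\kh$. At a fork $p_{ijk}$ such a
section is regular on $S_k$, so its polar coefficients along $\ell_{ij}$ vanish
at the fork. The leading polar coefficient of $u$, or the difference of the
residues, thus has bounded degree and $|K|$ zeros. Hence $u=0$.

\smallskip
(b) {\em The data $\sm$ of $v\in\kv_2$.} They are the local parts of the
$\nu_i$ at $\Pi$. For $k\in K$ the class $\nu_k$ is a sum of coboundaries as in
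\ref{L1}, of rational sections $Q_{kj}$ of $\ko_{\ell_{kj}}(1)$ with at most
simple poles at the base points and the forks. Indeed, poles at the forks
remove the parts of order 3. The rest is a linear relation among $\binom N2$
points for the degree $N-5$. These relations form a space of dimension $3N-6$,
which is exhausted by the $Q_{kj}$ with poles at the base points only.

The local part of $\nu_k$ at $p_{kjl}$ is $Q_{kj}-Q_{kl}$, and that of
$f\kappa_2$ is $\varpi_{kj}-\varpi_{kl}$, to leading order. So trivial data
satisfy \eqref{eqM} for $i\in K$. For $i\in J$ we only use that $\nu_i$ is a
relation for a degree $\ge N-r$.

\smallskip
(c) {\em The data $\sD$ of $v\in\kv_1$.} Here all $\nu_i$ vanish. For $k\in K$
we may assume $Q_{kl}=0$ for $l\in K$ by \ref{L1}, and then the other $Q_{kj}$
have too many zeros. For $i\in J$ the relation involves only $|K|$ general
points and a scheme of bounded length.

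So $\nu$ is the coboundary of sections $2b_{ij}/a_{ij}G_{ij}$ on the glued
lines. Call a rational section on a glued line {\em tame} if it has poles only
at the forks and at $Z_J$, and of bounded order. The $b_{ij}$ are tame sections
of $\ko(1)$: they are regular at $\Pi$ because of the order, regular at the
other base points by (V2), and their poles are bounded because $\m^r$
annihilates the local parts of $\xi_1$. Moreover $\xi_1$ has no local part at
$\Pi$ or at the base points outside $Z_J$.

Since $s_2$ vanishes on the lines, $\xi_2=0$ by (a). The first summand $\kr^*$
in \eqref{quot} maps to multiples of $s_2$. Hence the restrictions of $\Phi$
and $\dot G$ to the glued lines are globally defined and tame, and near $\Pi$
we have $v=\partial(\Phi,\dot G)$ with $\Phi,\dot G$ regular. By \eqref{PPhi}
and \eqref{kappa} both lie in $\m_p^2$. Counting zeros, we get on
$\ell_{ij}$
\[
\dot G=0,\qquad\Phi=w_{ij}G_{ij}^2,\qquad w_{ij}\text{ a tame section of }\ko(2).
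\]
Near $p$ we can write $\dot G=2\sum\delta_iG_i$, and we choose the sign of $b$
such that $b_{ij}=\delta_i+\delta_j$ at $p$. The values of $b$ and $w$ at $p$
determine $\sD$.

Suppose that $\sD$ belongs to trivial data with $\rho=0$. Then \eqref{eqE}
holds at $p$. Indeed, by \ref{frames}(c) the variation $\dot g_i=\delta_i$ has
such a $\sD$, and $w_{ij}=a_{ij}(\delta_i-\delta_j)$. After subtracting it we
have $\sD=0$. Then the matrix of the quadratic part of $\Phi$ annihilates $\bc$
and $\bh_0$, up to a mixed matrix. So its diagonal is that of a multiple of
$q_0$.

\smallskip
(d) {\em The data $\sd$ of $v\in\kv_0$.} Now $b=0$, so $\xi_1=0$ by (a), and
$v=\partial(\Phi,0)$ globally. The quadratic part of $\Phi$ at $p$ is that of
$\omega(p)q_0$. By \ref{LE}, $\omega$ is constant on $\Pi_0$, and then along
the lines also on $\Pi_1$ and $\Pi_2$. As $q_0$ comes from a constant matrix,
we may assume $\omega=0$.

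Then $\Phi/q_2$ has on $S_i$ a simple pole $d_{ij}/g_j$ along each glued line,
with a tame section $d_{ij}$ of $\ko(1)$. By \eqref{PPhi} and \eqref{kappa} the
values of the $d_{ij}$ determine $\sd$, and $\sd=0$ at $p$ if and only if
\begin{equation}\label{eqD}
\gamma_{ij}=(d_{ij}+d_{ji})/a_{ij}\qquad\text{and}\qquad a_i\gamma_{ij}-d_{ij}
\end{equation}
satisfy the cocycle condition at $p$.

A variation of the $a_i$ together with $\dot g_i=\gamma_ig_i$ gives
$d_{ij}=\dot a_{ij}-\gamma_ja_{ij}$. If $\sd=0$ on $\Pi_0$, then by \ref{coc}
we can subtract such a variation and get $d_{kl}=0$ for $k,l\in K$. If also
$\sd=0$ on $\Pi_1$, then for $i\in J$ the $d_{ik}$, $k\in K$, agree at the
crossings in $S_i$, and so do the $\gamma_{ik}$.
\end{sub}

\begin{sub}\label{triv}{\bf Trivial solutions:} Let $\Delta$ be the space of
all $\dot G=\sum\delta_iG_i$, where $\delta_i$ is a section of
$\hat\ko_{S_i}(1)$. We allow poles of such a bounded order that any sections
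$b_{ik}$, $k\in K$, as in (c) which agree at the crossings come from one
$\delta_i$. Let $\bar\kv$ be the span of the families $(P_p)_{p\in\Pi}$ of the
classes in $\kv$ and of the families \eqref{PG}, for all $\dot G\in\Delta$ and
all $F$. Filter it by the order. Let
\[
\kd=\kd_2\oplus\kd_1\oplus\kd_0
\]
consist of the data $\sm$, $\sD$, $\sd$ of its elements of order $\le2$,
$\le1$, $\le0$ respectively.

The descriptions in \ref{linedata} remain valid for $\kd$, except for a bounded
number of additional generators of $\kd_0$. In fact, \eqref{PG} has order 1,
and its $\sD$ is given by \eqref{eqE}. Its summand $F\dot G\kappa'(T)$ is of
the form \eqref{PPhi} with bounded poles. If all $\delta_i$ are linear,
\eqref{PG} comes from $\kv$, and these $\dot G$ have bounded codimension in
$\Delta$.

For a quadric $\rho$ and $\dot G\in\Delta$, the trivial data with the values
$\rho(p),\delta_i(p)$ are called {\em globally trivial}. They belong to $\kd$,
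as step 1) in the proof of \ref{rig} will show.
\end{sub}

\begin{sub}\label{glob}{\bf Lemma:} {\em Let $\Pi'$ be $\Pi_0$,
$\Pi_0\cup\Pi_1$ or $\Pi$. An element of $\kd$ which is trivial at each point
of $\Pi'$ agrees on $\Pi'$ with a globally trivial one.}

\begin{proof}
By \ref{LM} we may assume $\rho=0$ on $\Pi_0$, and then $Q_{kl}=0$ for
$k,l\in K$. For $i\in J$ the $Q_{ki}$ have bounded degree and satisfy
\eqref{tour} on $\Pi_1$. So they vanish if $\Pi'\supset\Pi_1$, and $\rho=0$ on
$\Pi'$ in all cases.

By \ref{LE} we may next assume $b_{kl}=w_{kl}=0$ for $k,l\in K$. If
$\Pi'\supset\Pi_1$, then \eqref{eqE} shows that the $b_{ik}$ agree at the
crossings in $S_i$ and that $w_{ik}=a_{ik}b_{ik}$. We remove them by an element
of $\Delta$. Then \eqref{eqE} gives $\delta=0$ at all points of $\Pi'$. Trivial
data with $\rho=0$ and $\delta=0$ are zero.
\end{proof}
\end{sub}

Let $\kd'$ be the image of $\kd$ in the sum over $p\in\Pi$ of the spaces of
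data modulo trivial data. Let $\kc\subset\Bbbk^\Pi$ be the space of linear
relations among the values of the test forms. A subscript $\Sigma\subset\Pi$
denotes the subspace of vectors supported on $\Sigma$.

\begin{sub}\label{dens}{\bf Lemma:} {\em For large $N$ and every non--empty
$\Sigma\subset\Pi$,}
\[
\dim\kd'_\Sigma+\dim\kc_\Sigma<|\Sigma| .
\]

\begin{proof}
The left side is a supermodular function of $\Sigma$. So the sets which
maximize its ratio to $|\Sigma|$ are closed under unions. Every permutation of
$K$ is induced by an automorphism of $\Bbbk$ which permutes the general
parameters. Therefore the largest maximizing set is a union of orbits of the
symmetric group of $K$. The orbits in $\Pi_0,\Pi_1,\Pi_2$ have $\binom{|K|}3$,
$\binom{|K|}2$, $|K|$ elements. So it suffices to show that the left side is
$o(N^3)$, $o(N^2)$, $o(N)$ for $\Sigma=\Pi$, $\Pi_1\cup\Pi_2$, $\Pi_2$
respectively.

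By \ref{glob} we may replace $\kd'_\Sigma$ by $\kd_\Sigma$. By \ref{linedata}
this has dimension $O(N^2)$, $O(N)$, $O(1)$ respectively. In detail, each line
carries a bounded number of parameters, and each $\nu_i$ with $i\in J$ carries
$O(N)$. Vanishing on $\Pi_0$ allows us to put the parameters on the lines
$\ell_{kl}$, $k,l\in K$, equal to zero. Vanishing on $\Pi_1$ then kills
$Q_{ki},b_{ik},w_{ik}$. It leaves a bounded number of parameters for the
$d_{ik},\gamma_{ik}$, as these agree at the crossings. It also leaves a bounded
number for $\nu_i$, $i\in J$, which is then a relation for a degree $\ge N-r$
supported on the lines $\ell_{ij}$, $j\in J$.

For $\kc$, choose a form $H$ of degree $o(N)$ which lies in $\mathfrak a$ at
the $O(N^2)$ points $z_{kl}$, $k,l\in K$. As the planes in $K$ are general, we
may assume that $H$ vanishes on no plane and on no line of $J$. For $i\in J$
choose likewise a form $H_i$ of degree $o(N)$ for the points $z_{ik}$, which
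does not vanish on $S_i$ or on any $\ell_{ij}$, $j\in J$. A power of the
equation of a cone over a plane curve will do. All multiples of degree $N-6$ of
\[
H\prod_{l\in J}g_l^r,\qquad HH_i\prod_{l\in J\ssm i}g_l^r,\qquad
HH_iH_j\,a_{ij}^r\prod_{l\in J\ssm\{i,j\}}g_l^r\quad(ij\text{ glued})
\]
are test forms. The first kind leaves $o(N^3)$ relations. The second kind
vanishes on the other planes of $J$ and leaves $o(N^2)$ relations on
$\Pi_1\cap S_i$. The third kind vanishes on the other lines of $J$ and leaves
$o(N)$ relations on $\Pi_2\cap\ell_{ij}$.
\end{proof}
\end{sub}

Now let $F^0$ be a general solution of \eqref{Fcond}, and
$\lambda_p=F^0(p)$. Over the field of Puiseux series in $\eps$,
\[
F=F^0+\eps^{-1}F^1
\]
is again a general solution.

\begin{sub}\label{rig}{\bf Proposition:} {\em For this $F$ and large $N$, the
lift in \ref{step} can be chosen such that the $P_p$, $p\in\Pi$, are given by
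\eqref{PG} for one $\dot G\in\Delta$.}

\begin{proof}
1) Rescale each $P_p(x)$ to $\eps^3P_p(\eps x)$. This multiplies the part of
order $d$ by $\eps^{3-d}$. If the rescaling of an element of $\bar\kv$ has a
limit for $\eps\to0$, then the data of the limit lie in $\kd$. This is seen by
using a basis adapted to the filtration. Under the rescaling $\kappa$ tends to
$\kappa^0$ and $F$ to $\lambda_p+f$.

Let $\kv^{\rm tr}\subset\bar\kv$ be spanned by \eqref{PW} for quadrics $W$ and
by \eqref{PG} for $\dot G\in\Delta$. The limits of these elements give exactly
the globally trivial data. Choose a linear projection $L$ from all data onto
the globally trivial ones, independent of the $\lambda_p$. There is an element
of $\kv^{\rm tr}$ after whose subtraction $L$ annihilates the rescaled data of
$(P_p)$. We have to show that then all $P_p$ vanish.

2) After the subtraction the $P_p$ are still of the form \eqref{PW}, by
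\ref{rank}. The equations \eqref{quad} also persist. For a quadric this is
\ref{step}(b). For $\dot G=\sum\delta_iG_i$ we subtract from $W_p$ a function
$W_p^0\in\m_p^2$ with $2W_p^0\kappa(F)=-\dot G\kappa'(F)$. Its square
annihilates $\kappa(F)$. The mixed term in \eqref{quad} is
\[
\sum_p\Res_p\bigl(h\dot GW_p\kappa'(F)\bigr)
=\sum_i\sum_{p\in\Pi\cap S_i}\Res_p(h\delta_i\nu_i).
\]
This vanishes by the residue theorem on the planes. Indeed, for $r$ large
enough in the definition of $\mathfrak a$, the form $h$ removes the poles along
the loose lines and all local parts outside $\Pi$.

3) Suppose that $(P_p)\ne0$. Multiply it by a power of $\eps$ such that its
rescaling has a non--zero limit $(\bar P_p)$. The rescaled map $W\mapsto P_p$
has rank 11, and its limit has rank at least 11, see \ref{rank}. So we can
choose the $W_p$ such that their rescalings have limits too. This choice does
not affect $W_p^2\kappa(F)$.

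Thus $\bar P_p$ is as in \ref{local}, with data $\mathsf z_p$ and residue
$Q_p$. We have $\mathsf z\in\kd\cap\ker L$, and $(Q_p)\in\kc$ by \eqref{quad}.
By \ref{glob}, $\mathsf z$ is determined by its image in $\kd'$. Let $\Sigma$
be the set of points where $\mathsf z_p$ is not trivial. If $\Sigma$ is empty,
then $\mathsf z=0$, and all $\bar P_p$ vanish by \ref{local}(a). So $\Sigma$ is
not empty.

Let $\Bbbk_0$ be the algebraic closure of the field generated by the data fixed
before $F^0$ and by the $\lambda_p$ with $p\notin\Sigma$. For $p\notin\Sigma$
the number $Q_p$ is algebraic over $\Bbbk_0(\mathsf z)$. So
$\Bbbk_0(\mathsf z,Q)$ has transcendence degree at most
$\dim\kd'_\Sigma+\dim\kc_\Sigma$ over $\Bbbk_0$. By \ref{local}(b) the
$|\Sigma|$ independent numbers $\lambda_p$, $p\in\Sigma$, are algebraic over
this field. This contradicts \ref{dens}.
\end{proof}
\end{sub}

\section{The reduced structure of $MI(n)$}\label{s7}

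\begin{sub}\label{lift}{\bf Proposition:} {\em Let $F$ and $N$ be as in
\ref{rig}. If a deformation $\ke_t$ of $\ke$ is induced by a point of $Y^+$
modulo $t^\mu$, then it is induced by a lift of this point modulo
$t^{\mu+1}$.}

\begin{proof}
The plan is as follows. We first embed $\ke_t(-N)$ in $\ko^2$. Then we use the
loose lines to remove the poles of $\dot G$ and of $\dot\varphi$. At the end we
recover the equations of $Y^+$. We work modulo $t^{\mu+1}$.

1) Take $v$ and $\dot G=\sum\delta_iG_i$ from \ref{rig}. Then $v\in\kv_1$ and
$b_{ij}=\delta_i+\delta_j$ on all glued lines. So $s_1\nu=0$ in
$H^1(\hat\kh(1))$, and $\xi_1=\xi_2=0$ by \ref{linedata}(a). Hence
$v=\partial(\Phi,2\dot G)$ as a deformation of $\kr$. The inclusions
$\ke(-S)\subset\kr\subset\ko^2$ therefore extend over $U$. The resulting map
$\ke_t(-N)\to\ko^2$ extends over $\P$ and has determinant
$(\tilde G+t^\mu\dot G)^2$. Thus $\ke_t$ arises from $\ke(\tilde y)$ by a
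variation $(\dot G,\dot\varphi)$ as in \ref{frames}(c). After applying a
constant matrix, \eqref{eqE} holds with $\omega=0$ and our $\delta_i$.

2) Let $\ell=\ell_{ij}$ be loose. In steps 2) and 3) we measure $\dot\varphi$
from a local lift for $\ell$. Near the generic point of $\ell$ we then have a
variation of the matrix \eqref{M} which changes the determinant by a multiple
of $xy$. So the variation of the upper right entry is a multiple of $xy$, and
can be absorbed in $\varphi_0$. The new function $\varphi$ on the double of the
surface $\tilde Q=0$ is therefore
\begin{equation}\label{near}
\varphi=\varphi_0+(\tilde Q+t^\mu\vartheta)/w ,
\end{equation}
where $\varphi_0$, $w$ and $\tilde Q=xy+t^\mu D$ are regular variations of the
functions in \eqref{M}, and $\vartheta$ is regular.

Along $\ell$, the residue of $\delta_i$ is $D$ and that of $\dot\varphi|S_i$ is
$(D+\vartheta)\psi_i$. The double pole of $\dot\varphi|S_i$ along $\ell_{ik}$
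has the coefficient $a_{ik}(\delta_i-\delta_k)$. Comparing at the fork, we see
that $\vartheta|\ell$ vanishes there. Outside $Z_J$ it is regular, since
$\psi_i,\psi_j$ have no common zero, and at $Z_J$ it has bounded poles. Hence
$\vartheta|\ell=0$.

Now expand \eqref{near} in the equation $x+t^\mu D/y$ of the varied plane. The
variation of the linear coefficient has the leading term $D\psi_i^2/\psi_jy^2$
along $\ell$. It has poles only along the lines of the arrangement. So $D$
vanishes at the $2|K|-O(1)$ zeros of $\psi_j$, and $D|\ell=0$. Thus all
$\delta_i$ are linear. We absorb them in $\tilde g$. By \eqref{PG} we then have
$\dot G=0$ and $P_p=0$ on $\Pi$.

3) We are now in the situation of \ref{linedata}(d) with $\sd=0$. After
changing $\tilde y$ we have $d_{kl}=0$ for $k,l\in K$. Write
$\vartheta=\vartheta_1x+\vartheta_2y$ in \eqref{near}. Then $\dot\varphi|S_i$
and $\dot\varphi|S_j$ are regular along $\ell$, and their difference on $\ell$
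is $\eta=\vartheta_2\psi_i-\vartheta_1\psi_j$. So the $d_{ik}$ have no pole at
the forks, and they are the restrictions of a linear form $d_i$.

The variations of $\psi_i,\psi_j$ have simple poles along $\ell$, with residues
$B_i\psi_i$ and $B_j\psi_j$, where
\[
B_i=-\eta/\psi_j-\dot w\psi_i,\qquad B_j=\eta/\psi_i-\dot w\psi_j,\qquad
\text{so that}\quad B_j\psi_i-B_i\psi_j=2\eta .
\]
The residues are regular on $\ell\ssm Z$ and have at most double poles at the
forks. By the last equation $B_i,B_j$ are then regular outside $Z_J$, and so
they have bounded degree. At the fork $p_{ijk}$, $\eta$ has a simple pole with
residue $d_i-d_j$. The double poles give $B_i=B_j$. The simple poles give
\[
B_i\cdot\Res(\psi_i-\psi_j)=2(d_i-d_j)\quad\text{at all }p_{ijk},\ k\in K .
\]
A rational function of bounded degree cannot take $|K|$ algebraically
independent values at these points. By \ref{lines} we obtain
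\begin{equation}\label{reg}
B_i=B_j=\eta=0 .
\end{equation}

The double pole of $\dot\psi_i$ along $\ell_{ik}$ has the coefficient
$2d_{ik}+d_{ki}$. So $d_{ki}$ has no pole at the forks either. Apply \ref{L1}
to the $\gamma_{ik}$ multiplied by a general linear form. It shows that they
equal one constant $\gamma_i$. We absorb $d_i$ and $\gamma_i$ in $\tilde y$.
Then \eqref{eqD} on $\Pi_2$ gives $d_{ij}=0$ on all glued lines.

4) Denote the data of $\ke_t$ by $\varphi_{i,t}$. By \eqref{reg} they are
regular along the loose lines and agree on them. On $S_i$ the function
$\varphi_{i,t}$ has the poles $\tilde a_{ij}/\tilde g_j$ along the glued lines.
For loose $ij$ the poles at the forks show that $\tilde a_{ij}$ vanishes on
$\ell_{ij}$. So $\varphi_{i,t}-\sum_j\tilde a_{ij}/\tilde g_j$ is a constant on
$S_i$. We remove these constants by adding multiples of $t^\mu g_i$ to the
$\tilde a_i$. The agreement on a loose line then says that $\tilde a_{ij}$ is a
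multiple of $\tilde g_i-\tilde g_j$.

Finally we solve \eqref{phi} for $F$ on each plane. By \ref{lines} the results
are regular, agree on the glued lines and satisfy \eqref{Fcond}. So they come
from one form of degree $N-2$. We have found the required point of $Y^+$.
\end{proof}
\end{sub}

\begin{sub}\label{main}{\bf Theorem:} {\em Let $y$ be an admissible point of
$Y_\Gamma$, let $N$ be large and $n=N(N-2)-2e$. Let $\ke$ be the bundle of a
general point of $Y^+$ over $y$. Then

(a) $(MI(n)_{\rm red},[\ke])$ is smoothly equivalent to
$((Y_\Gamma)_{\rm red},y)$;

(b) every component of $MI(n)$ through $[\ke]$ is generically non--reduced.}

\begin{proof}
(a) Choose a slice in $Y^+$ transversal to the orbit of $\mathbf G$. By
\ref{imm} its completion is a closed subscheme of the deformation space of
$\ke$. By \ref{lift} it contains all formal arcs. So the two have the same
reduction, and $Y^+_{\rm red}\to MI(n)_{\rm red}$ is smooth at our point. This
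is an open condition. It therefore holds also at points over $y$ which are
defined over the original field.

The union of the loose lines is flat over $Y_\Gamma$ near $y$. At a fork it is
one line. At any other point it is the Cohen--Macaulay curve defined by the
quotients of $G$ by the equations of the groups in \ref{adm}(ii). So for large
$N$ the linear equations \eqref{Fcond} have constant rank. They are solvable,
and hence $Y^+_{\rm red}\to(Y_\Gamma)_{\rm red}$ is smooth.

(b) Let $I_d$ be the space of forms of degree $d$ which vanish on the loose
lines. For $h\in I_{N-6}$ the section $h\sigma^2$ of $\End\ke(N-4)|S$ has a
coboundary in $H^1\End\ke(-4)$. Its product with a quartic $h'$ is the
Kodaira--Spencer class of $\dot F=hh'$. By \ref{imm} we get
$h^1\End\ke(-4)\ge\dim I_{N-6}$. Now \eqref{rr} gives
\[
h^1\End\ke-\dim_{[\ke]}MI(n)\ge8n-3+\dim I_{N-6}-\dim I_{N-2}-8N
=6N^2-O(N)>0 .
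\]
The same estimate holds at all nearby points. So $MI(n)$ is singular everywhere
near $[\ke]$.
\end{proof}
\end{sub}

For $J=\emptyset$ we obtain

\begin{sub}{\bf Corollary:} {\em For large $N$, the scheme $MI(N^2-2N)$ has a
generically non--reduced component of dimension $\binom{N+1}3+8N-7$ whose
reduction is unirational.}
\end{sub}

\section{Murphy's law}\label{s8}

By \ref{main}, the Theorem of the introduction follows from

\begin{sub}{\bf Proposition:} {\em For $X$ of finite type over $\mathbb Z$,
every $(X_\Bbbk,x)$ is smoothly equivalent to some $(Y_\Gamma,y)$ with $y$
admissible.}

\begin{proof}
1) Attach to $(g,a)$ the line $\{(s,a-sg)\ |\ s\in\Bbbk\}$ in
$\mathbb A^5\subset\P_5$. Two lines with different directions meet if and only
if $a_{ij}\wedge(g_i-g_j)=0$. So $Y_\Gamma$ is an open part of the scheme of
configurations of lines in $\P_5$ with the incidences prescribed by $\Gamma$.

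By Mn\"ev's theorem in the form of \cite[Theorem 3.1]{V}, $(X_\Bbbk,x)$ is
smoothly equivalent to a point of a scheme of configurations of distinct points
$p$ and lines $l$ in $\P_2$ with prescribed incidences. We replace a line
through $p_1,\dots,p_s$, $s>3$, by $s-2$ copies, the $j$--th of which is
required to contain $p_1,p_2,p_{j+2}$ only. This does not change the scheme. So
each $l$ has at most three marked points. We may assume that there are at least
three points and three lines.

Project $\P_5$ to $\P_2$ from a plane $C=\langle o_1,o_2,o_3\rangle$, and let
$H_l$ be the hyperplane over $l$. Choose a general line $A_p$ through $o_1$
over each $p$, and general lines $B_l\ni o_2$ and $C_l\ni o_3$ in each $H_l$.
Put $W_l=\langle B_l,C_l\rangle$. Then $p\in l$ if and only if $A_p$ meets
$W_l$. In that case $A_p,B_l,C_l$ have a unique transversal $T_{pl}$, which we
include for the marked points.

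The edges of $\Gamma$ join any two $A$'s, any two $B$'s, any two $C$'s, and
each $T_{pl}$ to $A_p,B_l,C_l$. Lines which meet pairwise and are not coplanar
are concurrent, also in families. So every nearby configuration has the same
form, and $Y_\Gamma$ is locally smooth over the incidence scheme.

2) We examine the position of these lines. Say that $B_l,C_l,T_{pl}$ have index
$l$. When $B_l$ and $C_l$ vary, all lines without this index stay fixed. A line
of index $l$ then is a general line of $H_l$ through $o_2$, through $o_3$, or
meeting $A_p$. So it lies in no fixed 3--space, and it meets a fixed plane only
if this contains $o_2$, $o_3$ or $A_p$ respectively. Also $T_{pl}$ is a general
transversal of $B_l,C_l$ when $A_p$ varies. It follows that two lines meet only
if they form an edge, and that no three are coplanar. We claim moreover:

{\em A line $L$ which meets the plane $E$ of two incident lines meets one of
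them.} Note that $E\cap C$ is a single point $o_i$, which lies on one of the
two lines. If $L$ has an index which neither of them has, the claim follows
from what was just said. If $L$ shares the index $l$ with exactly one of them,
then $E\cap W_l$ is that line. If it shares it with both, the claim is read off
from $\Gamma$. Let finally $L=A_p$. If $o_1\in E$, or if one of the two lines
is a $T_{pl}$, we are done. Otherwise $E$ does not depend on $A_p$ and meets
$\langle C,A_p\rangle$ in at most a line, which $A_p$ avoids.

{\em No four mutually skew lines lie in a 3--space.} At most one of them could
be an $A_p$, so some index $l$ occurs. Any two of the lines span the 3--space,
so $l$ occurs at least three times. Then the 3--space is $W_l$, and all four
lines have index $l$. This is impossible, since there are at most three
$T_{pl}$.

3) Now choose general coordinates in $\P_5$. The points $[g_i]$ are obtained by
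cutting the lines with a general hyperplane and projecting from a general point
of it. Any three of them are independent, because no three lines are coplanar.
Four of them are dependent only if the four lines lie in a 3--space. Indeed,
otherwise four general points, one on each line, span a 3--space which contains
none of the lines, as one sees by projecting from each line.

For skew lines, $a_{ij}\notin\langle g_i,g_j\rangle$. If $ij$ is the only edge
among $i,j,l$, then by the first claim the three lines span a $\P_4$. So no
fourth plane passes through $S_i\cap S_j\cap S_l$, and
$a_{il}\notin\langle g_i,g_j,g_l\rangle$. This point is a fork. At any other
point, being glued is a transitive relation among the planes through it, and by
the second claim its classes have at most three elements. So the configuration
is admissible.
\end{proof}
\end{sub}

\begin{thebibliography}{CTT}
\bibitem[Ca]{Cat} F.~Catanese, Babbage's conjecture, contact of surfaces,
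symmetric determinantal varieties and applications, Invent. Math. 63 (1981),
433--465.
\bibitem[CTT]{CTT} I.~Coand\u a, A.~Tikhomirov, G.~Trautmann, Irreducibility
and smoothness of the moduli space of mathematical 5--instantons over $\P_3$,
Internat. J. Math. 14 (2003), 1--45; arXiv:math/0206064.
\bibitem[H]{H} R.~Hartshorne, Stable reflexive sheaves, Math. Ann. 254 (1980),
121--176.
\bibitem[JMT]{JMT} M.~Jardim, D.~Markushevich, A.~S.~Tikhomirov, New divisors
in the boundary of the instanton moduli space, arXiv:1501.00736.
\bibitem[JV]{JV} M.~Jardim, M.~Verbitsky, Trihyperk\"ahler reduction and
instanton bundles on $\mathbb{CP}^3$, Compos. Math. 150 (2014), 1836--1868;
arXiv:1103.4431.
\bibitem[KO]{KO} P.~I.~Katsylo, G.~Ottaviani, Regularity of the moduli space of
instanton bundles $MI_{\P^3}(5)$, Transform. Groups 8 (2003), 147--158.
\bibitem[K]{K} J.~O.~Kleppe, Moduli spaces of reflexive sheaves of rank 2,
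arXiv:0803.1077.
\bibitem[L]{L} A.~Lavrov, A new non-reduced moduli component of rank 2
semistable sheaves on $\P^3$, arXiv:2012.05611.
\bibitem[T1]{T1} A.~S.~Tikhomirov, Moduli of mathematical instanton vector
bundles with odd $c_2$ on projective space, Izv. Math. 76 (2012), 991--1073.
\bibitem[T2]{T2} A.~S.~Tikhomirov, Moduli of mathematical instanton vector
bundles with even $c_2$ on projective space, Izv. Math. 77 (2013), 1195--1223.
\bibitem[V]{V} R.~Vakil, Murphy's law in algebraic geometry: badly-behaved
deformation spaces, Invent. Math. 164 (2006), 569--590.
\end{thebibliography}

\end{document}
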